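\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,a4wide}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\K{\mathcal{K}}
\def\E{\mathcal{E}}
\def\w{\wedge}
\def\ep{\varepsilon}
\def\Hom{\operatorname{Hom}}
\def\Ann{\operatorname{Ann}}
\def\vol{\operatorname{vol}}
\def\la{\langle}
\def\ra{\rangle}
\def\go{\rightsquigarrow}

\begin{document}
\title{Geometrically formal six-manifolds of negative Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $(S^3\times S^3)\#(S^3\times S^3)$, and infinitely many other simply connected six-manifolds with the same Betti numbers, carry smooth Riemannian metrics for which all exterior products of harmonic forms are harmonic. Thus, already in dimension six, a simply connected geometrically formal manifold need not have the real cohomology algebra of a compact symmetric space, and need not be rationally elliptic.
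\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(M^n,g)$ be a closed oriented Riemannian manifold. Hodge theory identifies the real cohomology of $M$ with the space of harmonic forms. This identification usually ignores products, and Sullivan \cite{Sul} observed that there are topological obstructions to making it multiplicative.

\begin{defi}\cite{Kot}
A metric is formal if its harmonic forms are closed under the exterior product. A closed oriented manifold carrying such a metric is geometrically formal.
\end{defi}

The model examples are the compact symmetric spaces. In low dimensions they account for all cohomology algebras that occur.

\begin{teo}\cite{Kot}\label{kot}
A geometrically formal manifold of dimension at most four has the real cohomology algebra of a compact symmetric space.
\end{teo}

Grosjean and Nagy \cite{GN} asked how far this persists in higher dimensions, and studied dimension six. They showed that there a formal metric has a compatible symplectic form if $b_1\neq1$ and $b_2\geqslant2$, unless the cohomology is that of $\mathbb T^3\times S^3$. Later work supported the rigid picture for simply connected manifolds. Kotschick and Terzi\'c \cite{KT} excluded many six-dimensional biquotients and sphere bundles. They also found formal homogeneous metrics on spaces not homotopy equivalent to symmetric ones, but these have the real cohomology of a product of spheres. Terzi\'c \cite{Te} obtained the conclusion of Theorem \ref{kot} for rationally elliptic six-manifolds with $b_2\leqslant2$ and for six-dimensional biquotients with $b_2=3$. She excluded the rationally hyperbolic six-manifolds with $b_2\leqslant2$ and $b_3=0$, and argued that rationally hyperbolic examples should not be expected. The formal metrics listed by Amann and Ziller \cite{AZ} all come from parallel harmonic forms or from homogeneity.

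We show that the rigid picture fails in dimension six, in the range $b_2=0$ where no symplectic form is available.

\begin{teo}\label{main}
The manifold $(S^3\times S^3)\#(S^3\times S^3)$ admits a smooth formal metric. More generally, let $X_0$ be a compact connected parallelisable $5$-manifold with non-empty boundary and the rational homology of a point, and let $\Sigma=\partial(X_0\times D^2)$. Then
$$M=\Sigma\,\#\,(S^3\times S^3)\,\#\,(S^3\times S^3)$$
is geometrically formal.
\end{teo}

Here $\Sigma$ is a rational homology sphere, so $b_1(M)=b_2(M)=0$, $b_3(M)=4$ and $\chi(M)=-2$.

\begin{coro}\label{cor}
\begin{itemize}
\item[(i)] There are infinitely many homotopy types of simply connected geometrically formal six-manifolds whose real cohomology algebra is not that of a compact symmetric space.
\item[(ii)] Simply connected, rationally hyperbolic, geometrically formal manifolds exist in dimension six and in every dimension $n\geqslant8$. In every even dimension $n\geqslant6$ they can be chosen with negative Euler characteristic.
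\end{itemize}
\end{coro}

\begin{rema}
By Theorem \ref{kot}, six is the least even dimension in which (i) can happen. We do not treat dimension five.
\end{rema}

The task is to find a conformal class whose four harmonic $3$-forms are orthogonal and of equal length at every point. Across a hypersurface this is an ill-posed evolution equation in which the metric acts as a control. We write $M$ as the double of a manifold $W$ and solve the problem on each half by the Cauchy--Kovalevskaya theorem. The two solutions do not match along $\partial W$. In Section \ref{cont} we show that very degenerate metrics produce explicit elementary changes of the boundary data. In Section \ref{ctrl} we show that commutators of these changes carry one set of boundary data arbitrarily close to the other. The remaining error is removed by the correction theorem of Section \ref{corr}.

The general methods have well-known sources. Combining approximate controllability with a local exact result, and gaining directions through Lie brackets, are standard in control theory \cite{AS,Co}. Cancelling an error by the quadratic effect of fast oscillations goes back to Nash \cite{Na} and Gromov \cite{Gr}, and improving the cancellation by an inner iteration to K\"all\'en \cite{Ka}. We prove the versions we need.

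The algebra of Section \ref{alg} depends on $b_3=4$. It would be interesting to know for which $k\geqslant3$ the connected sum of $k$ copies of $S^3\times S^3$ is geometrically formal.

\section{Some algebraic facts}\label{alg}
Let $V=\R^4$, with its inner product, its orthogonal complex structure $J$ and the form $Q(a,b)=\la Ja,b\ra$. For a symmetric bilinear form $S$ on $V$, let $\pi(S)$ be the trace-free part of $S+S(J\cdot,J\cdot)$. The image of $\pi$ has dimension three, and its non-zero elements are non-degenerate.

Most forms below depend linearly on an element of $V$, written as a subscript. For two such forms we put
$$[\beta,\rho]_{ab}=\beta_a\w\rho_b-\beta_b\w\rho_a .$$

\subsection{Frames}
A \emph{frame} on an oriented six-dimensional vector space is a pair $p=(g,\alpha)$, with $g$ an inner product and $0\neq\alpha\in\Hom(V,\Lambda^3)$, such that
\begin{equation}\label{frame}
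\star\alpha_a=\alpha_{Ja},\qquad \pi\big(g(\alpha_\cdot,\alpha_\cdot)\big)=0 .
\end{equation}
Then $g(\alpha_a,\alpha_b)$ is a positive multiple of $\la a,b\ra$. The conditions are conformally invariant, so we regard $g$ as a conformal class. Let $\K$ be the set of frames. A \emph{solution} on an oriented six-manifold is a smooth field of frames with $d\alpha=0$.

\begin{lema}\label{reduce}
A closed six-manifold with $b_1=b_2=0$ and $b_3=4$ which carries a solution is geometrically formal.
\end{lema}
\begin{proof}
Rescale $g$ so that $g(\alpha_a,\alpha_b)=\la a,b\ra$. The $\alpha_a$ are closed and coclosed, so they are all the harmonic $3$-forms. Their products are $\alpha_a\w\alpha_b=Q(a,b)\vol_g$.
\end{proof}

In particular, the quadratic map
$$G(\alpha)=\tfrac12[\alpha,\alpha]\ \in\ (\Lambda^2V^*/\R Q)\otimes\Lambda^6$$
vanishes on $\K$.

Let $\xi\neq0$ be a covector, $U=\ker\xi$, and $\nu$ a volume form on $U$ with $\xi\w\nu$ positive. We identify a $3$-form $\rho$ on $U$ with a bivector by $\tau\w\rho=\tau(\rho)\nu$ for $\tau\in\Lambda^2U^*$. Choose a line complementary to $U$ and write $\alpha=\rho+\xi\w\sigma$. The conformal classes for which this line is orthogonal to $U$ correspond bijectively to the inner products $\gamma$ on $U$, by $g=(\vol_\gamma/\nu)^2\xi^2+\gamma$. In these terms \eqref{frame} reads
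\begin{equation}\label{split}
\sigma_a=\Lambda^2\gamma(\rho_{Ja}),\qquad \pi(S_\gamma)=0,\qquad\text{where } S_\gamma(a,b)=\Lambda^2\gamma(\rho_a,\rho_b).
\end{equation}
Let $F(\rho)=\{\gamma>0:\pi(S_\gamma)=0\}$. We call $\gamma\in F(\rho)$ \emph{regular}, and the corresponding frame \emph{$\xi$-regular}, if $\gamma\mapsto\pi(S_\gamma)$ is a submersion at $\gamma$. Near such a frame $\K$ is a manifold and $(g,\alpha)\mapsto\rho$ is a submersion on $\K$. We denote its fibre through the given frame by $\K_\xi$.

\subsection{Markings and isotropic planes}
Let $\rho\in\Hom(V,\Lambda^2U)$. For $v\in U^*$ put $A_v=\iota_v\rho:V\to\ker v$. We call $v$ a \emph{marking} of $\rho$ if $A_v$ has rank at least three.

\begin{lema}\label{mark}
If $v$ is a marking, the linear map $k\mapsto\pi(A_v^*k)$ on symmetric forms on $U$ is onto, and its kernel contains inner products.
\end{lema}
\begin{proof}
This is clear in rank four. In rank three take an orthonormal basis $l,Jl,m,Jm$ of $V$ with $A_vl=0$. Then $S=A_v^*k$ is an arbitrary form with $l$ in its kernel. The entries $S(Jl,Jl)$, $S(Jl,m)$, $S(Jl,Jm)$ give the three components of $\pi(S)$, and $S=\operatorname{diag}(0,2,1,1)$ comes from an inner product.
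\end{proof}

For $\gamma=\ep^{-1}v^2+\ep k$ we have
\begin{equation}\label{eps}
\Lambda^2\gamma(\rho_a)=v\w k(A_va)+\ep^2\Lambda^2k(\rho_a),\qquad S_\gamma=A_v^*k+\ep^2S_k .
\end{equation}
So an inner product $k$ in the kernel of Lemma \ref{mark} can be changed by $O(\ep^2)$ to make $\gamma$ a regular element of $F(\rho)$. These $k$ form a convex set. Hence, for a family of $\rho$'s over a compact space, a continuous marking determines a homotopy class of regular sections of $F(\rho)$. We call it the \emph{class of $v$}. It is unchanged by homotopies of $v$ through markings, and it is carried along by small changes of $\rho$.

The determinant of $A_v$ is the cubic form $f$ on $U^*$ defined by
$$A_ve_1\w A_ve_2\w A_ve_3\w A_ve_4=f(v)\,\iota_v\nu^{-1}.$$
If $A_v$ has rank at most two, then $f(v)=0$ and $df(v)=0$. If it has rank three, let $l$ span its kernel and let $u$ span, modulo $v$, the annihilator of its image. Then $df(v)$ is a non-zero multiple of $\iota_u\rho_l$. A zero of $f$ with $df\ne0$ is called \emph{simple}. We call $\rho$ \emph{reduced} if $f$ is non-zero and has no repeated factor. This is an open condition, and it implies that $\rho$ is injective.

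\begin{lema}\label{codim}
\begin{itemize}
\item[(i)] The non-reduced $\rho$ lie in an algebraic set of codimension at least six.
\item[(ii)] If $\rho$ is reduced, its markings form a connected set, which contains simple zeros of $f$.
\end{itemize}
\end{lema}
\begin{proof}
(i) We work over $\mathbb C$. Non-injective maps have codimension seven, so we count subspaces $\rho(V)$ in $Gr(4,10)$, which has dimension $24$. Let $Z\subset\mathbb P(\rho(V))$ be the set of decomposable elements.

If $f(v)=df(v)=0$, then $\iota_vz=0$ for some $z\in Z$. Indeed, in rank at most two $\rho(V)$ contains a pencil in $\Lambda^2\ker v$, on which the Pfaffian has a zero. In rank three $\iota_u\rho_l=\iota_v\rho_l=0$, so $\rho_l$ is decomposable.

Suppose $\dim Z\geqslant2$. As $Z$ is cut out by the quadrics $z\w z=0$, either it contains a plane, or these quadrics are proportional and $\rho(V)\subset\Lambda^2\mathbb C^4$. The two cases give families of dimension at most $13$ and $12$.

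Suppose $\dim Z\leqslant1$ and $v(e_0)^2$ divides $f$, where $0\neq e_0\in U$. The projective $3$-space $v(e_0)=0$ is covered by the planes $\iota_vz=0$, $z\in Z$, so it contains infinitely many of them. Hence, in a suitable basis $e_0,\dots,e_4$ of $U$,
$$\rho(V)=\operatorname{span}(e_0\w e_1,\ e_0\w e_2,\ y,\ y').$$
Such subspaces depend on $4+4+12=20$ parameters. The vanishing of the derivative of $f$ at $e^i$ in the direction $e^0$ gives $y_{i3}y'_{i4}=y_{i4}y'_{i3}$ for $i=1,2$. These two equations involve disjoint variables, so the dimension is at most $18$.

(ii) The covectors which are not markings lie in the singular set of $f$, of codimension at least two. The real zero set has codimension one because $f$ is odd.
\end{proof}

Let $\Ann\subset\Lambda^2U^*$ be the annihilator of $\rho(V)$. An \emph{isotropic plane} is a decomposable $0\ne w\in\Ann$. It is \emph{regular} if $w=v\w u$ with $v$ a simple zero of $f$. Every simple zero lies in a regular plane. Let $T_w=\{x:x\w w=0\}$, the tangent space at $w$ to the cone of decomposable forms. If $w$ is regular then $\rho(V)\cap\Lambda^2\ker w=0$, that is,
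\begin{equation}\label{reg}
T_w+\Ann=\Lambda^2U^*,\qquad \dim(T_w\cap\Ann)=3 .
\end{equation}
So the isotropic planes near $w$ form, up to scale, a smooth analytic surface, and they are all regular.

\begin{lema}\label{three}
Let $\rho$ be reduced and let $w$ be a regular plane. After adding to $\rho$ a suitable element of $\Hom(V,\Lambda^2\ker w)$, we obtain a reduced map which has three regular planes with pairwise non-zero exterior products.
\end{lema}
\begin{proof}
If the exterior product is not identically zero on pairs of points of the surface above, three generic points will do, and we add nothing. Otherwise the surface spans a space of decomposable forms inside $T_w\cap\Ann$, necessarily of dimension three. This space is not $\Lambda^2\Pi$ for a $3$-space $\Pi\subset U^*$, since $\Pi$ would contain $v$ and $A_v$ would have rank at most two. So it is $e^0\w\operatorname{span}(e^1,e^2,e^3)$ in some basis with $w=e^0\w e^1$.

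Writing $e_{ij}=e_i\w e_j$, we get $\rho_a=x_ae_{04}+e_1\w z_a+b_a$ with $z_a\in\ker w$ and $b_a\in\Lambda^2\ker w$. By regularity $a\mapsto(x_a,z_a)$ is bijective. We may change $b$ freely, so we can arrange
$$\rho(V)=\operatorname{span}(e_{04},\ e_{12}+e_{34},\ e_{13}+e_{24},\ e_{14}+e_{23}).$$
Then $f$ is a multiple of $v_4(v_1^2-v_2^2+v_3^2-v_4^2)$, which is reduced. The forms
$$x(e^{12}-e^{34})+y(e^{13}-e^{24})+z(e^{14}-e^{23}),\qquad y^2=x^2+z^2\neq0,$$
are isotropic planes. None lies in $v_4=0$, so each contains a simple zero of $f$. Distinct points of this conic have non-zero product.
\end{proof}

\subsection{A good frame}
Consider the following properties of a frame $p$.
\begin{itemize}
\item[(P1)] $p$ is $\xi$-regular for every $\xi\neq0$.
\item[(P2)] The map $\beta\mapsto[\beta,\alpha]$ from $\Hom(V,\Lambda^2)$ to $\Lambda^2V^*\otimes\Lambda^5$ is onto.
\end{itemize}
Given (P1), choose near $p$ a submersion $\Psi=(G,\Psi')$ on the space of all pairs $(g,\alpha)$ whose zero set is $\K$. Let $\E$ be the target of $\Psi'$. A \emph{wave} with covector $\xi$ is a vector $z=(h,\xi\w b)\in\ker D\Psi$, that is, a tangent vector to $\K_\xi$. Note that $D^2G(z,z)=0$ for a wave.
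\begin{itemize}
\item[(P3)] $\E$ is positively spanned by the image of $D_g\Psi'$ and the vectors $D^2\Psi'(z,z)$, where $z$ runs over all waves.
\end{itemize}
These three properties together are open. By the separation theorem, (P3) is equivalent to the following statement, which does not involve $\Psi'$.
\begin{itemize}
\item[(P3$'$)] Let $\ell$ be a linear function of $\alpha$ which vanishes on $T_p\K$. If the Hessian of $\ell|_{\K_\xi}$ at $p$ is non-positive for every $\xi$, then $\ell$ is a component of $DG$.
\end{itemize}

Write $\R^6=\mathbb C^3=V\oplus\operatorname{span}(e_5,e_6)$, identify vectors with covectors, and let $\star$ now be the Hodge operator of $V$. For $B\in GL(V)$ with $\pi(B^TB)=0$, the Euclidean metric and
$$\alpha_a=e^{56}\w Ba-\star BJa$$
form a frame $p_B$. For $B=1$ we have $\alpha_a=\omega\w a$, where $\omega$ is the K\"ahler form of $\mathbb C^3$.

\begin{lema}\label{model}
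The frame $p_1$ satisfies (P1) and (P2). The restrictions $\rho^\xi$ of $\alpha$ to $\ker\xi$, for $\xi\in S^5$, have a continuous marking whose class contains the section of $F(\rho^\xi)$ given by $p_1$.
\end{lema}
\begin{proof}
Put $R=J\xi$ and $Y=\{\xi,R\}^\perp$, and let $\varpi$ be the K\"ahler bivector of $Y$. For $\theta=x\xi+yR+\theta_Y\in\R^6$, the restriction of $\omega\w\theta$ to $\ker\xi$ is the bivector $y\varpi-R\w J\theta_Y$. Every inner product on $\ker\xi$ is uniquely $\gamma=s(R+u)^2+k$, with $s>0$, $u\in Y$ and $k$ an inner product on $Y$. The squared norm of our bivector is then
$$s\,|J(\theta_Y-yu)|_k^2+y^2|\varpi|_k^2 .$$
This formula gives a diffeomorphism from inner products $\gamma$ onto inner products on $\R^6/\R\xi$. In these coordinates $\pi(S_\gamma)$ is linear. It is onto, as in Lemma \ref{mark}, because $V\to\R^6/\R\xi$ has rank at least three. So $F(\rho^\xi)$ is convex and consists of regular points. This proves (P1), and shows that any two sections are homotopic.

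For $v=R+u$, the kernel of $A_v$ is $V\cap\operatorname{span}(\xi,R+u)$. Take for $u$ the projection of $e_5$ to $Y$. If $\xi\in V$, then $R+u=R+e_5\notin V$. Hence $v$ is always a marking.

By duality, (P2) says that $1$-forms $\theta^{ab}=-\theta^{ba}$ with $\sum_b\theta^{ab}\w\omega\w e^b=0$ vanish. Multiplication by $\omega$ is injective on $2$-forms, so Cartan's lemma gives $\theta^{ab}=\sum_c\theta^{abc}e^c$ with $\theta^{abc}$ symmetric in $b,c$. A tensor which is skew in $a,b$ and symmetric in $b,c$ is zero.
\end{proof}

\begin{lema}\label{second}
If $B$ is close to $1$ and $B^TB$ is not scalar, then $p_B$ satisfies (P3).
\end{lema}
\begin{proof}
Let $\ell$ be as in (P3$'$), and let $\mathcal S$ be the space of symmetric $k$ with $\pi(B^TkB)=0$. Take first $\xi=e^5$ and $\gamma=(e^6+u)^2+k$, with $u\in V$ and $k\in\mathcal S$ near $1$. The corresponding frames in $\K_\xi$ have
\begin{equation}\label{fam}
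\alpha_a=e^5\w(e^6+u)\w kBa-\star BJa .
\end{equation}
The Hessian of $\ell$ on this family is bilinear in $u$ and $k-1$. Being semi-definite, it is zero. So $\ell$ kills $a\mapsto e^5\w u\w kBa$ for all $u\in V$ and $k\in\mathcal S$. Since $\K$ is $GL^+(6)$-invariant, $\ell$ also kills $a\mapsto e^5\w\iota_X\star BJa$ for all $X\in V$.

We claim that these elements span $\Hom(V,e^5\w\Lambda^2V)$. It suffices to check this for $B=1$. Let $T(a;x,y)$, skew in $x,y$, be orthogonal to the first family. For each $u$, the symmetric part $H_u$ of $(a,y)\mapsto T(a;u,y)$ is then a trace-free Hermitian endomorphism of $V=\mathbb C^2$, and $\la H_uu,u\ra=0$. Write $H_u=L(u)+L(u)^*$, with $L$ complex linear and trace-free. Then $L(u)u=0$, so $L(u)y=\det(u,y)m$ for a fixed vector $m$. Taking traces gives $m=0$. Hence $T$ is totally skew, say $T=\star X'$. Its product with $a\mapsto\iota_X\star Ja$ is a non-zero multiple of $\la X',JX\ra$, and the claim follows. The same argument applies with $e^6$ in place of $e^5$.

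Thus $\ell$ depends only on the components $\alpha_a=e^{56}\w Pa-\star P'a$. Among such forms, $\K$ is invariant under $(P,P')\mapsto(TP,(T^T)^{-1}P')$ for $T\in GL^+(V)$. So $\ell$ is the derivative of $\operatorname{tr}(C^TP^TP')$ for some matrix $C$. By \eqref{fam}, $C$ is orthogonal to $(\ker\pi)J$. It is therefore the sum of a skew matrix orthogonal to $J$ and a symmetric matrix commuting with $J$. The skew part gives a component of $DG$. We subtract it, assume $C$ symmetric, and show that $C=0$. We now have
$$\ell(\delta\alpha)\vol=\sum_{a,b}C^{ab}\,\delta\alpha_a\w(e^{56}\w Bb+\star BJb).$$

Take $\xi=e^5+\tau x$ with $x\in V$. Let $y^i$ and $z^i$ be the bivectors representing the restrictions of $e^{56}\w e^i$ and $\star e^i$ to $\ker\xi$. Insert \eqref{split} in the last formula. The terms of type $yy$ and $zz$ cancel because $CJ$ is skew. Up to a constant and a sign, we find on $\K_\xi$
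$$\ell=2\sum_{i,j}D^{ij}\Lambda^2\gamma(y^i,z^j),\qquad D=BCB^T .$$
Identify $\ker\xi$ with $V\oplus\R e_6$ by projection. Then $y^i=\pm\tau\star(x\w e^i)$ and $z^j=\pm e_j\w e_6$. Write $\gamma|_V=1+k$ and $\gamma(e_6,\cdot)|_V=u$. As $D$ is symmetric,
$$\ell=\pm2\tau\star\sum_i x\w e^i\w kDe_i\w u .$$
Divide by $\tau>0$ and let $\tau\to0$. The base point tends to $k=u=0$, where this polynomial has zero differential. The tangent spaces to $F(\rho^\xi)$ tend to a space containing all $(k,u)\in\mathcal S\times V$. So the bilinear expression is semi-definite on $\mathcal S\times V$, hence zero, for every $x$. This says that $D$ commutes with every $k\in\mathcal S$.

If $y,y'$ were eigenvectors of $D$ with different eigenvalues, their symmetric product would be a rank two matrix orthogonal to $\mathcal S$. But the non-zero elements of $\mathcal S^\perp=B(\operatorname{im}\pi)B^T$ are invertible. So $D$ is scalar and $C$ is a multiple of $(B^TB)^{-1}$. This matrix does not commute with $J$, because $B^TB$ is non-scalar and lies in $\ker\pi$. Hence $C=0$.
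\end{proof}

\begin{pro}\label{good}
Arbitrarily close to $p_1$ there is an open set of frames which satisfy (P1)--(P3) and
\begin{itemize}
\item[(P4)] $\rho^\xi$ is reduced for every $\xi\in S^5$, and the section of $F(\rho^\xi)$ given by the frame lies in the class of a continuous marking.
\end{itemize}
\end{pro}
\begin{proof}
By Lemmas \ref{model} and \ref{second}, everything except reducedness holds near a suitable $p_B$. By (P1) and Lemma \ref{codim}, the pairs $(p,\xi)$ with $\rho^\xi$ non-reduced have codimension at least six in $\K\times S^5$. Their projection to $\K$ is closed and nowhere dense.
\end{proof}

\section{Correcting approximate solutions}\label{corr}
Let $W$ be a compact connected oriented six-manifold with boundary. Let $p^0=(g^0,\alpha^0)$ be a solution on $W$ whose frames satisfy (P1)--(P3). We write nearby conformal classes as $g^0\exp h$ with $h$ trace-free, so that pairs $p$ become sections of a vector bundle. A tubular neighbourhood provides a fibrewise submersion $\Psi=(G,\Psi')$ near $p^0$ with zero set $\K$. Call a smooth pair $p$ near $p^0$ \emph{admissible} if $d\alpha=0$, $\int_WG(\alpha)=0$, and $\Psi(p)$ vanishes to infinite order along $\partial W$.

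\begin{pro}\label{exact}
There is an integer $m$ such that every admissible $p$ which is sufficiently $C^m$-close to $p^0$ has the same infinite jet along $\partial W$ as some solution on $W$.
\end{pro}

We write $\|\cdot\|_s$ for the $C^s$ norm. One step of the iteration is the following.

\begin{lema}\label{stage}
For each $K$ there is $m(K)$ with the following property. Let $p$ be admissible and lie in a fixed small $C^0$-neighbourhood of $p^0$. Assume
$$\|p\|_s\leqslant B\lambda^s\quad(s\leqslant m(K)),\qquad \|\Psi(p)\|_0\leqslant\delta\leqslant\lambda^{-2},$$
where $\lambda\geqslant\lambda(K,B)$. Put $\mu=\lambda^{1.1}$ and $\Lambda=\lambda^{1.2}$. Then there is $z=(h,d\beta)$, with $h$ and $\beta$ supported in the interior of $W$, such that
$$\|z\|_s\leqslant C(s,K)(\delta\mu)^{1/2}\Lambda^s\ \text{ for all }s,\qquad \|\Psi(p+z)\|_0\leqslant C(K,B)\big((\delta\mu)^{3/2}+\lambda^{2-K/10}\big).$$
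\end{lema}
\begin{proof}
Call a term \emph{negligible} if it is bounded by $C(K,B)\lambda^{2-K/10}$. Call it \emph{slow of size $\vartheta$} if its $C^s$ norm is at most $C(s,K)\vartheta\mu^s$ for every $s$. A \emph{residual of size $\vartheta$} is a pair $(d\eta,r)$ with $\mu\eta$ and $r$ slow of size $\vartheta$.

\emph{Smoothing.} Since $\int_W G=0$, the Poincar\'e lemma with supports, applied in finitely many cubes, gives $G(\alpha)=d\eta_0$. Here $\eta_0$ vanishes to infinite order along $\partial W$ and $\|\eta_0\|_s\leqslant C_s\|G(\alpha)\|_s$. Cut off $\eta_0$ and $\Psi'(p)$ within distance $2(K+2)/\mu$ of $\partial W$, and mollify at scale $1/\mu$ with a kernel having sufficiently many vanishing moments. Since $\lambda/\mu=\lambda^{-1/10}$ and both terms vanish to infinite order on $\partial W$, the errors are negligible. So $\Psi(p)$ is, up to a negligible term, a residual of size $\delta\mu$ supported at distance at least $(K+2)/\mu$ from $\partial W$. At distance at least $1/\mu$ from $\partial W$ we also mollify $p$ to $\bar p$, slow of size $1$, with $p-\bar p$ negligible in $C^1$. All derivatives of $\Psi$ below are taken at $\bar p$.

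\emph{Oscillating terms.} Let $\varphi$ be a fixed function without critical points. We have
$$d\big(e^{i\Lambda\varphi}b/i\Lambda\big)=e^{i\Lambda\varphi}\big(d\varphi\w b+db/i\Lambda\big),$$
and by (P1) the map $(h,b)\mapsto D\Psi(h,d\varphi\w b)$ is onto. Solving successively for $K$ amplitudes, each smaller than the previous one by a factor $\mu/\Lambda$, we obtain two facts.
\begin{itemize}
\item[(a)] If $q$ is slow, then $e^{i\Lambda\varphi}q$ is, up to a negligible term, $D\Psi(h,d\beta)$ for a perturbation of the same size, phase and support.
\item[(b)] If $z_0$ is a slow field of waves with covector $d\varphi$, there is a perturbation $(h,d\beta)=e^{i\Lambda\varphi}(z_0+\cdots)$ with the same support on which $D\Psi$ is negligible. The omitted terms are smaller by a factor $\mu/\Lambda$.
\end{itemize}

\emph{Reducing a residual.} Let $(d\eta,r)$ be a residual of size $\vartheta$. By (P2) choose a slow $\beta_0$ of size $\vartheta/\mu$ with $[\beta_0,\bar\alpha]=-\eta$ modulo $Q$. Since $\alpha$ is closed, $DG(d\beta_0)=-d\eta$ up to a negligible term. Adding $d\beta_0$ therefore leaves a residual $(0,r')$ with $|r'|\leqslant\vartheta'=C\vartheta$.

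By (P3) and compactness, $W$ is covered by finitely many charts with the following data. There are linear functions $\varphi_j$ and waves $z_j(\bar p)$ with covectors $d\varphi_j$, and every $e\in\E$ with $|e|\leqslant1$ can be written
$$e=D_g\Psi'\,h(\bar p,e)+\sum_ja_j(\bar p,e)^2D^2\Psi'(z_j,z_j)$$
with $h$ and $a_j>0$ smooth. Choose functions $\chi_i$ supported in these charts with $\sum\chi_i^2=1$. Choose a slow cutoff $\chi$, equal to $1$ on the support of $r'$ and supported within distance $1/\mu$ of it. Put $e=-r'/\vartheta'$. In each chart add the slow metric perturbation $\vartheta'\chi^2\chi_i^2h(\bar p,e)$, and the real perturbations given by (b) with leading terms
$$2\sqrt{\vartheta'}\,\chi\chi_i\,a_j(\bar p,e)\cos(\Lambda\varphi_j)\,z_j .$$
We rescale the phases by constants so that the differentials of any two of them have widely different lengths. Their sums and differences then have no critical points.

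Consider the non-oscillating part of the effect of these perturbations on $\Psi$, to second order. Its $\E$-component is $-\chi^2r'=-r'$, plus a slow term of size $\vartheta\mu/\Lambda$. Its $G$-component is the exterior derivative of the non-oscillating part of $\frac12[\beta,d\beta]$, which is slow of size $\vartheta/\Lambda$. So the new residual has size $\vartheta\mu/\Lambda$.

\emph{Conclusion.} Repeat this reduction $K$ times, starting from $\vartheta=\delta\mu$ and rescaling the phases as above each time. The last residual is negligible, and all supports stay in the interior of $W$. The products of the oscillating perturbations also contain terms with non-zero phase. They have size at most $\delta\mu$, and we cancel them by (a). All remaining terms in the Taylor expansion of $\Psi$ are $O((\delta\mu)^{3/2})$. Finally, $z$ was built from mollified data, so the constants in its bounds do not depend on $B$.
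\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}]
Put $\lambda_{q+1}=\lambda_q^{1.2}$, and $K(P)=12P+42$ for integers $P\geqslant13$. Suppose $\|\Psi(p_q)\|_0\leqslant\lambda_q^{-P}$. Lemma \ref{stage} with $K=K(P)$ gives, for $\lambda_q$ large, an admissible $p_{q+1}=p_q+z_q$ with
$$\|\Psi(p_{q+1})\|_0\leqslant\lambda_{q+1}^{-P-1},\qquad \|z_q\|_s\leqslant C(s,K(P))\,\lambda_q^{-(P-1.1)/2}\lambda_{q+1}^s .$$
Call this a step of level $P$. As long as only levels at most $P$ have been used, the second estimate gives $\|p_q\|_s\leqslant B(P)\lambda_q^s$ for $s\leqslant m(K(P))$. Here $B(P)$ depends only on $P$ and on a bound for the $C^{m(K(P))}$ norm of the initial pair. So there is a threshold $\lambda(P)$ beyond which steps of level $P$ are possible. We enlarge it so that $C(s,K(P))\leqslant\lambda(P)$ for $s\leqslant P$.

Take $m=m(K(13))$. Fix $\lambda_0\geqslant\lambda(13)$, so large that the $p_q$ stay in the required $C^0$-neighbourhood. If $p$ is $C^m$-close enough to $p^0$, we can start at level $13$. Raise the level from $P$ to $P+1$ whenever $\lambda_q\geqslant\lambda(P+1)$. The levels tend to infinity, so $\sum z_q$ converges in every $C^s$. Its sum vanishes to infinite order along $\partial W$, and the limit of the $p_q$ is a solution.
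\end{proof}

\section{Continuation across a hypersurface}\label{cont}
Let $N$ be a closed real-analytic $5$-manifold with an analytic volume form $\nu$. A \emph{state} is a closed $\rho\in\Hom(V,\Omega^3(N))$. States carry the $C^\infty$ topology. A marking of a state is a $1$-form which is a marking at each point. By \eqref{split}, solutions on $N\times I$ with $\partial_t$ orthogonal to $N$ are paths of states with
\begin{equation}\label{evo}
\partial_t\rho=d\big(\Lambda^2\gamma(\rho J)\big),\qquad\gamma\in F(\rho).
\end{equation}

A $t$-dependent object is called analytic if it extends holomorphically to a fixed complex neighbourhood of $N$, smoothly in $t$. We use the density of analytic sections among smooth ones \cite{Gra}. We also use the Cauchy--Kovalevskaya theorem in the following form, a consequence of \cite{Ni}.

\begin{lema}\label{CK}
Consider quasi-linear systems $\partial_tz=\ep H_\ep(t,y,z,\partial_yz)$ for $0\leqslant t\leqslant1$. Assume their coefficients are smooth in $t$, and holomorphic and uniformly bounded for $y$ in a fixed complex neighbourhood of $N$ and $z$ in a fixed ball. If $\ep$ is small and $z(0)=O(\ep)$ on that neighbourhood, there is an analytic solution on $[0,1]$, and it is $O(\ep)$ on a smaller neighbourhood.
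\end{lema}

\subsection{Ends}
An \emph{end} at $\rho$ is an analytic solution of \eqref{evo} on $N\times(-\delta,0]$, with final state $\rho$ and regular final metric. The homotopy class of that metric is the \emph{class} of the end. A \emph{law} is a regular metric $\Gamma(t,y,\rho)\in F(\rho)$, smooth in $t$ and analytic in $(y,\rho)$, defined for $\rho$ near a given state or path. Any analytic family of regular metrics extends to a law, by nearest point projection onto $F(\rho)$. In particular every end obeys a law, which we may extend to small $t>0$.

\begin{lema}\label{switch}
Suppose an end at $\rho$ and a law $\Gamma$ have the same class. For all small $\tau>0$, the end extends smoothly by time $\tau$ to an end which obeys $\Gamma$ near $t=\tau$. The state changes by $O(\tau)$ on a complex neighbourhood of $N$.
\end{lema}
\begin{proof}
Join the law of the end to $\Gamma$ by a smooth family of laws $\Gamma^s$, constant near $s=0$ and $s=1$. Solve \eqref{evo} with $\gamma=\Gamma^{t/\tau}$. After rescaling time, Lemma \ref{CK} applies with $\ep=\tau$. The old and new solutions obey the same equation near $t=0$, so their infinite jets agree there.
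\end{proof}

\begin{defi}
For marked states we write $(\rho,v)\go(\rho',v')$ if the following holds. For every neighbourhood $O'$ of $\rho'$ there is a neighbourhood $O$ of $\rho$ such that every end in the class of $v$ at a state of $O$ extends to an end in the class of $v'$ at a state of $O'$.
\end{defi}

This relation is transitive. It is closed in $\rho'$, and it is unaffected by homotopies of markings. The states $\rho,\rho'$ need not be analytic.

\subsection{Degenerate metrics}
In the limit $\ep\to0$ of \eqref{eps}, equation \eqref{evo} becomes
\begin{equation}\label{lim}
\partial_t\rho=d(v\w\theta),\qquad\theta=k(AJ),\quad A=\iota_v\rho,\quad \pi(A^*k)=0,\quad k>0 ,
\end{equation}
where $v$ is a fixed marking. Up to sign, $A$ is the $4$-form $v\w\rho$, and $v\w d(v\w\theta)=v\w dv\w\theta$. Hence
\begin{equation}\label{ode}
\partial_tA=\kappa\theta ,
\end{equation}
where $\kappa:(\ker v)^*\to\ker v$ is a skew map determined by $v\w dv$. This is an ordinary differential equation at each point of $N$, and $\rho$ is recovered from its solution by integration.

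\begin{lema}\label{arc}
If $\rho_t$, $0\leqslant t\leqslant1$, is a smooth solution of \eqref{lim} and $v$ marks every $\rho_t$, then $(\rho_0,v)\go(\rho_1,v)$.
\end{lema}
\begin{proof}
For $A$ near $A_t$, project the given $k_t$ orthogonally onto the kernel in Lemma \ref{mark}. This defines $k(t,y,A)$ and $\theta(t,y,A)$. By \eqref{ode}, the solution of \eqref{lim} then depends continuously in $C^\infty$ on $v$, $k_t$ and the initial state. We may therefore assume that $v$ and $k_t$ are analytic, and that an end at an analytic state $\rho^0(0)$ near $\rho_0$ is given. The corresponding solution $(\rho^0,A^0)$ of \eqref{lim} is analytic. It suffices to extend the end to one arbitrarily close to $\rho^0(1)$.

By \eqref{eps} and the implicit function theorem, there are laws $\Gamma_\ep$ in the class of $v$ for which \eqref{evo} becomes
$$\partial_t\rho=d\big(v\w\theta(t,y,A)\big)+\ep^2d\sigma_\ep(t,y,\rho),\qquad\partial_tA=\kappa\theta(t,y,A)+\ep^2\iota_vd\sigma_\ep(t,y,\rho).$$
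Here $\sigma_\ep$ is holomorphic and bounded, uniformly in $\ep$. Use Lemma \ref{switch} with $\tau=\ep^2$ to pass to $\Gamma_\ep$. If we go first to a fixed $\Gamma_{\ep_0}$ and then through the laws $\Gamma_{\ep'}$, $\ep\leqslant\ep'\leqslant\ep_0$, the estimate of that lemma is uniform in $\ep$.

Treat $A$ and $\rho$ as independent unknowns; the system preserves the relation $A=\iota_v\rho$. Let $\mathcal U(t,y)$ be the fundamental matrix of the linearisation of \eqref{ode} along $A^0$. Substitute $A=A^0+\ep\,\mathcal Ua$ and $\rho=\rho^0+r$. The system for $(a,r)$ has the form of Lemma \ref{CK}, with data $O(\ep)$ at time $\tau$. So the solution exists up to $t=1$, and $r=O(\ep)$.
\end{proof}

\subsection{Moves}
Let $w=v\w u$ be a field of regular isotropic planes for $\rho$ on an open set, and let $c$ be a $V^*$-valued function with compact support in this set. The passage
$$\rho\longmapsto\rho+d(c\otimes w)$$
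is called a \emph{move}. Since $w\w w=0$ and $w\w dw=0$, the field $w$ is still isotropic afterwards. If $c$ is $C^0$-small, $v\w\rho$ and $u\w\rho$ change little, however large $dc$ may be. So $w$ stays regular, and the move is undone by $-c$.

\begin{lema}\label{move}
Let $(\rho,v)$ be marked. Suppose that near $y_0$ the marking $v$ is a simple zero of $f$, lying in the isotropic plane $w=v\w u$. If $c$ is supported in a small neighbourhood of $y_0$ and is $C^0$-small, then
$$(\rho,v)\go(\rho+d(c\otimes w),v).$$
The smallness required depends only on $C^1$ bounds for $v,u$, on $C^0$ bounds for $v\w\rho$ and $u\w\rho$, and on lower bounds in the non-degeneracy assumptions.
\end{lema}
\begin{proof}
Choose a $1$-form $v'$ with $df(v)(v')\neq0$ near $y_0$, and use the markings $v_\delta=v+\delta v'$ for small $\delta>0$. Near $y_0$ choose coframes of $\ker v_\delta$, smooth in $\delta$, whose fourth member is $u$. Then $A=(A',\delta a)$, where $A':V\to\R^3$ and initially $a=\rho(v',u)$. The matrix $\hat A=(A',a)$ is invertible, also for $\delta=0$.

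Put $m=\hat A^{-1}e_4$, and let $c_*$ be the initial value of $\la m,J\cdot\ra$. The map $S\mapsto S(m,J\cdot)$ from $\ker\pi$ to $V^*$ is onto. So for $c_0$ near $c_*$ and $\hat A$ near its initial value, we can choose smoothly a positive $S\in\ker\pi$ with $S(m,J\cdot)=c_0$.

Let $\chi\geqslant0$ be a small cutoff function. Define $\hat k$ by $\hat A^*\hat k=\chi S$, and put
$$k=\delta D^{-1}\hat kD^{-1}+\delta^2k_0,\qquad D=\operatorname{diag}(1,1,1,\delta).$$
Here $k_0(y,A)$ is a positive solution of $\pi(A^*k_0)=0$, defined on all of $N$. Then $k>0$ and $\pi(A^*k)=0$. Moreover $\theta=(\delta\theta',\chi c_0+O(\delta^2))$, where $\theta'$ and the error are smooth in $(\hat A,\delta)$.

Since $\kappa_{44}=0$, the fourth component of $\kappa\theta$ is divisible by $\delta$. Thus \eqref{ode} is an equation for $\hat A$ which is smooth up to $\delta=0$, with right-hand side $O(\chi+\delta)$. For small $\chi$ and $\delta$ it can be solved on $[0,1]$. As $\delta\to0$, the final state converges in $C^\infty$ to $\rho+d(\chi c_0\otimes w)$. Lemma \ref{arc} and the closedness of $\go$ prove the assertion for $c=\chi c_0$.

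Replacing $v'$ by $-v'$ replaces $c_*$ by $-c_*$. For small $\chi$ we can therefore perform in turn the moves with coefficients $\chi(c_*+c')$ and $\chi(-c_*+c')$, for any small $c'$. Their composite has coefficient $2\chi c'$. Taking $\chi$ constant near $y_0$ proves the lemma.
\end{proof}

Suppose now that $(\rho,v)$ is any marked state which is reduced at $y_0$, and let $w$ be any regular plane at $y_0$. By Lemma \ref{codim}, $v$ is homotopic, by a homotopy supported near $y_0$, to a marking which lies in $w$ near $y_0$. After a small move we can undo the homotopy. Hence \emph{all sufficiently small moves near $y_0$ along $w$ satisfy $\go$ with the original marking}, uniformly for nearby states.

\section{Controllability}\label{ctrl}
Moves have a conservation law, which we record as follows. An \emph{increment} is a pair $x=(\beta,\eta)$ with $\beta\in\Hom(V,\Omega^2(N))$ and $\eta\in\Lambda^2V^*\otimes\Omega^4(N)$. It is \emph{balanced} at $\rho$ if
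\begin{equation}\label{bal}
[\beta,\rho]+\tfrac12[\beta,d\beta]=d\eta ,
\end{equation}
and \emph{tangent} at $\rho$ if $[\beta,\rho]=d\eta$. Increments form a group under
$$(\beta,\eta)(\beta',\eta')=(\beta+\beta',\ \eta+\eta'+\tfrac12[\beta,\beta']).$$
Expanding \eqref{bal} shows that if $x$ is balanced at $\rho$ and $x'$ is balanced at $\rho+d\beta$, then $xx'$ is balanced at $\rho$. The increment $(c\otimes w,0)$ of a move is balanced. So, for fixed $\rho$, moves act on balanced increments by right multiplication, the current state being $\rho+d\beta$.

We use the Gevrey norms
$$\|x\|_R=\sum_I\frac{R^{|I|}}{(I!)^2}\sup|\partial^Ix| ,$$
computed in finitely many analytic charts. They are algebra norms. A differentiation or a change of chart costs a fixed factor in $R$ and a fixed power of $R^{-1}$ in the norm. All cutoff functions in this section are taken in this Gevrey class.

\begin{pro}\label{newton}
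Let $(\rho,v)$ be a marked analytic state which is everywhere reduced, and let $\mathcal G\subset GL(V)$ be compact. For every small $R>0$ there is $\delta>0$ such that, if $x=(\beta,\eta)$ is balanced at $\rho$ and $\|x\|_R<\delta$, then
$$\big((\rho+d\beta)\circ r,\,v\big)\go(\rho\circ r,\,v)\qquad\text{for all }r\in\mathcal G .$$
\end{pro}
\begin{proof}
We construct a sequence of moves which drives $x$ to $0$ in $C^\infty$. Moves are $GL(V)$-equivariant, and the bounds in Lemma \ref{move} are uniform over $\mathcal G$. So it is enough to take $r=1$.

\emph{Step 1: attainable vector fields.} Let $w$ be a regular plane at $y_0$. By \eqref{reg}, the pairing with $\rho$ maps $T_w$ onto $V^*$; let $L:V^*\to T_w$ be any right inverse. Choose a $4$-dimensional analytic slice of the cone of decomposable forms through $w$, tangent to the image of $L$. Each nearby $\rho'$ has a unique isotropic plane $w(\rho')$ in the slice near $w$. It is analytic in $\rho'$, and at the base point
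\begin{equation}\label{dw}
Dw(\delta\rho)=-L(w\w\delta\rho).
\end{equation}
We always perform moves along such planes $w(\rho')$, evaluated at the current state. A move does not change its own plane, so its inverse is again a move.

Call a vector field $Z$ on the space of increments \emph{attainable} if there is a finite composition of moves, with coefficients polynomial in a parameter $h$, whose Taylor expansion is
$$\Phi_h(x)=x+h^mZ(x)+O(h^{m+1})$$
for some $m\geqslant1$. Inverses, compositions and commutators, together with substitutions $h\mapsto h^j$, show that the attainable fields are closed under negatives, sums and Lie brackets. They are also closed under conjugation by a fixed move. We record a field by its increment at the current state.

The basic fields are $(s,0)$, with $s=c\otimes w(\rho')$. For two fields of the form $(s,0)$ and $(s',0)$, the bracket is
\begin{equation}\label{br}
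\big(Ds'(ds)-Ds(ds'),\ [s,s']\big).
\end{equation}
Let $y^i$ be a coordinate. Subtracting the bracket of $s$ and $y^is'$ from the bracket of $y^is$ and $s'$ gives the attainable field
\begin{equation}\label{tens}
\big(Ds'(dy^i\w s)+Ds(dy^i\w s'),\ 0\big).
\end{equation}
It contains no derivatives of $c$ or $c'$. So we can multiply it by any function $\zeta$ supported near $y_0$, by putting $\zeta$ into $c$.

\emph{Step 2: spanning.} Assume first that $\rho(y_0)$ has three regular planes $w,w',w''$ with pairwise non-zero products. By \eqref{dw}, the value at $y_0$ of the field \eqref{tens} for the planes $w,w'$ is the element
$$c'\otimes L'c+c\otimes Lc'$$
multiplied by $-dy^i\w w\w w'/\nu$, which is non-zero for some $i$. Its pairing with $\rho$ is $c'\otimes c+c\otimes c'$. So these elements realise every symmetric pairing.

Next form the same elements for $(w,w'')$ and $(w',w'')$, with the same $L''$, and subtract. This gives $c\otimes(L-L')c'$. We have $T_w+T_{w'}=\Lambda^2U^*$, so every element of $\Ann$ is a difference $t-t'$, with $t\in T_w$ and $t'\in T_{w'}$ having the same pairing $c'$ with $\rho$. Generically $c'\neq0$, and then $t=Lc'$ and $t'=L'c'$ for suitable $L,L'$. So we obtain all of $V^*\otimes\Ann$. Altogether, finitely many fields \eqref{tens} span the bundle $\{\beta:[\beta,\rho]=0\}$ at $y_0$, and hence near $y_0$.

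Now bracket $\zeta c\otimes w$, or $\zeta c\otimes w'$, with a fixed combination of fields \eqref{tens} whose value at $y_0$ is $c'\otimes t$, where $t\in\Ann$. By \eqref{br}, the second component at $y_0$ is $\zeta(c\w c')\otimes(w\w t)$, or the same with $w'$. By \eqref{reg} we have $w\w\Ann=w\w\Lambda^2U^*$, and
$$w\w\Lambda^2U^*+w'\w\Lambda^2U^*=\Lambda^4U^* .$$
So these second components span $\Lambda^2V^*\otimes\Lambda^4$ near $y_0$.

All these fields give tangent increments, since moves preserve \eqref{bal}. Given a tangent increment supported near $y_0$, we first match its second component. The remainder satisfies $[\beta,\rho]=0$, and we match it by fields \eqref{tens}. Thus the increment equals $Z(\zeta)$ at $x=0$. Here $Z(\zeta)$ is an attainable field linear in a finite set of functions $\zeta$, and $\zeta$ is obtained from the increment by a linear differential operator.

If the three planes do not exist, we use Lemma \ref{three}. A move $T$ with $c(y_0)=0$ adds $dc\w w$ to $\rho(y_0)$, and this is an arbitrary element of $\Hom(V,\Lambda^2\ker w)$. We can take $c$ as $C^0$-small as we like. So we can fix $T$ such that Lemma \ref{move} applies to $T$ near $\rho$ and to $T^{-1}$ near $T\rho$, and such that $T\rho$ is reduced and has three planes as above at $y_0$. The derivative of $T$ is an invertible linear differential operator between tangent increments at $\rho$ and at $T\rho$, and its inverse is of the same kind. Conjugating by $T$ the fields constructed at $T\rho$ gives the same conclusion as before, in a smaller neighbourhood of $y_0$.

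\emph{Step 3: globalising.} Since $\rho$ is injective, $\beta\mapsto[\beta,\rho]$ has a pointwise right inverse $\mathcal R$. Let $\chi_i$ be a finite partition of unity subordinate to the neighbourhoods of Step 2. A tangent increment $(\beta,\eta)$ is the sum of the tangent increments $(\chi_i\beta+\mathcal R(d\chi_i\w\eta),\chi_i\eta)$. Moreover, for any $x=(\beta,\eta)$ the increment
$$\bar x=\big(\beta+\mathcal R(d\eta-[\beta,\rho]),\ \eta\big)$$
is tangent. If $x$ is balanced, then $\bar x-x$ is quadratic in the $1$-jet of $x$.

Composing the local constructions, we obtain one composition of moves
$$\Phi_h(\zeta)(x)=x+h^mZ(\zeta)(x)+O(h^{m+1}),$$
with $Z$ linear in $\zeta$, and a linear differential operator $\mathcal L$ with $Z(\mathcal Lx)(0)=\bar x$.

\emph{Step 4: iteration.} The value of $\Phi_h(\zeta)(x)$ at $y$ is a function of $y$, $h$ and finite jets of $x$ and $\zeta$ at $y$. It is of Gevrey class in $y$, and holomorphic in the other variables near the origin. Let $x$ be balanced with $\|x\|_R\leqslant\delta$. Put $h^m=CR^{-C}\delta$ and $\zeta=-h^{-m}\mathcal Lx$, with $C$ so large that the relevant jets of $\zeta$ are small in the algebra norm. Then $x'=\Phi_h(\zeta)(x)$ is balanced. It differs from $x-\bar x$ by multiples of $h^{m+1}$ and of $h^m$ times jets of $x$. Hence there are constants $C_1$ and $0<\vartheta<1$ such that
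$$\|x'\|_{\vartheta R}\leqslant C_1R^{-C_1}\delta^{1+1/m},$$
provided $C_1R^{-C_1}\delta^{1/m}$ is small.

Iterate with radii $R_n=\vartheta^nR$. If the initial $\delta$ is small, the norms $\delta_n=\|x_n\|_{R_n}$ decrease faster than any geometric sequence. Since $\|x_n\|_{C^s}\leqslant C_sR_n^{-s}\delta_n$, we get $x_n\to0$ in $C^\infty$.

Apart from the fixed moves $T^{\pm1}$, every move used has coefficient $O(h)$, and is applied to a state $C^2$-close to $\rho$ or to one of the $T\rho$. So Lemma \ref{move} and the observation following it apply to all of them. Transitivity and closedness of $\go$ finish the proof.
\end{proof}

\section{Formal metrics on doubles}
Let $X$ be the boundary connected sum of $X_0$ and two copies of $S^3\times D^2$, and let $W$ be $X\times[-1,1]$ with its corners rounded. The double of $W$ is $\partial(X\times D^2)=M$. The group $H_3(W,\R)$ has a basis given by the two spheres $S^3\times\{0\}$. With real coefficients, $H^3(W)\to H^3(\partial W)$ is injective and the intersection form of $W$ is zero.

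\subsection{The two halves}
\begin{lema}\label{half}
There is an analytic solution $(g,\alpha)$ on a neighbourhood of $W$, with $N=\partial W$ an analytic hypersurface, such that:
\begin{itemize}
\item[(i)] all its frames satisfy (P1)--(P3);
\item[(ii)] its state $\rho$ on $N$ is everywhere reduced, and its end at $\rho$ is in the class of a marking $v$;
\item[(iii)] $V_0=\{a:\alpha_a\text{ is exact on }W\}$ is a Lagrangian plane for $Q$.
\end{itemize}
\end{lema}
\begin{proof}
Take a frame $p$ very close to $p_1$ in the open set of Proposition \ref{good}. Let $(\rho^0,\gamma^0)$ be its data on $\R^5=\ker e^4$. Consider the planes
$$\Pi_1=\operatorname{span}(e_1,e_5,e_6),\qquad\Pi_2=\operatorname{span}(e_3+te_2,e_5,e_6).$$
Restriction of $\rho^0$ to them gives $l_1,l_2\in V^*$. For $p_1$ these are $e_1$ and $e_3+te_2$, and $Q(e_1,e_3+te_2)=t$. So for $p$ we can choose a small $t$ such that $l_1,l_2$ are independent and have a Lagrangian common kernel.

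Immerse $X_0$ in $\R^5$ \cite{Hi} and pull back $\rho^0$. On the $j$-th copy of $S^3\times D^2$ choose a framing along $S^3$ which sends $TS^3$ to $\Pi_j$, and which is a coordinate framing near one point. It turns $\rho^0$ into forms $\rho'+dy_1\w\tau_1+dy_2\w\tau_2$ along $S^3$, where $\rho'$ is a top-degree form on $S^3$ and $y_1,y_2$ are coordinates on $D^2$. The closed forms $\rho'+d(y_1\tau_1+y_2\tau_2)$ agree with these along $S^3$. Their periods are a non-zero multiple of $l_j$, and they have constant coefficients near the chosen point. Make the discs $D^2$ small. Join the three pieces at places where the coefficients are constant, by bands immersed in $\R^5$.

We obtain closed forms on $X$ which, in a framing of $X$, are uniformly close to $\rho^0$. Approximate them by analytic closed forms with the same periods, on a slightly larger manifold. Choose a law close to $\gamma^0$ and solve \eqref{evo} near $X\times\{0\}$ by the Cauchy--Kovalevskaya theorem. Realise $W$ as a thin neighbourhood of $X\times\{0\}$ with analytic boundary. In a framing of $W$, all frames of this solution lie in the open set of Proposition \ref{good}. This gives (i). Pulling back (P4) by the conormal map $N\to S^5$ gives (ii), where we use geodesic normal coordinates near $N$. Finally, $V_0=\ker l_1\cap\ker l_2$.
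\end{proof}

Put $V_1=JV_0$, so that $V=V_0\oplus V_1$ orthogonally. Let $r_s\in GL(V)$ be the identity on $V_1$ and rotate $V_0$ by $s$ half-turns. Then $r_1$ is orthogonal and anticommutes with $J$. Hence $(g,\alpha\circ r_1)$ is a solution on the manifold $W'$ obtained from $W$ by reversing the orientation. Its frames satisfy (P1)--(P3), and its state on $N$ is $\rho\circ r_1$. Since $F(\rho\circ r_1)=F(\rho)$, its metric along $N$ is again in the class of $v$.

\begin{lema}\label{rot}
We have $(\rho,v)\go(\rho\circ r_1,v)$.
\end{lema}
\begin{proof}
For $a\in V_0$ write $\rho_a=d\theta_a$, with $\theta_a$ analytic and linear in $a$. The classes $[\rho_b]$, $b\in V_1$, form a two-dimensional subspace of $H^3(N)$. By Poincar\'e duality, we can add closed analytic forms to $\theta_a$ so that $\int_N\theta_a\w\rho_b=0$ for all $b\in V_1$.

Put $\beta_a=\theta_{r_sa}-\theta_a$ for $a\in V_0$, and $\beta_a=0$ for $a\in V_1$. Then $\rho+d\beta=\rho\circ r_s$. The integral over $N$ of the left-hand side of \eqref{bal} vanishes if one index lies in $V_1$. For $a,b\in V_0$ it equals
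$$\int_N\theta_{r_sa}\w d\theta_{r_sb}-\int_N\theta_a\w d\theta_b .$$
This is zero, because a skew form on a plane is invariant under rotations. By Hodge theory there is an analytic $\eta$ making $(\beta,\eta)$ balanced. Both $\beta$ and $\eta$ are $O(s)$ on a fixed complex neighbourhood of $N$.

Proposition \ref{newton} now gives $(\rho\circ r_{t+s},v)\go(\rho\circ r_t,v)$ for all $0\leqslant t\leqslant1$ and all small $|s|$, uniformly in $t$. Finitely many such steps lead from $r_0$ to $r_1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{rot}, the solution on $W$ extends over a collar $N\times[0,T]$ to an end in the class of $v$, at a state arbitrarily close to $\rho\circ r_1$. By Lemma \ref{switch}, we may also assume that it finishes with the law obeyed by the solution on $W'$ near $N$. Equation \eqref{evo} expresses each $t$-derivative through the state and the law. So, for any given $m$, the jet of order $m+1$ at the end is arbitrarily close to that of the solution on $W'$.

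Glue $W'$ to $W\cup(N\times[0,T])$ to obtain $M$. The two states on the gluing hypersurface differ by a small exact form. Apply Borel's lemma to the metric and to a primitive of the difference of the $3$-forms, and cut off. This gives a smooth pair $(\tilde g,\tilde\alpha)$ on $M$, with $d\tilde\alpha=0$, which is our solution outside $W'$ and is arbitrarily $C^m$-close to $(g,\alpha\circ r_1)$ on $W'$.

It remains to arrange that $\int_{W'}G(\tilde\alpha)=0$. The skew form $I(a,b)=\int_{W'}\tilde\alpha_a\w\tilde\alpha_b$ is close to a multiple of $Q$.

Let $a,b\in V_0$. The forms $\tilde\alpha_a,\tilde\alpha_b$ are exact on $M\setminus W'$, so their classes come from $H^3_c(\operatorname{int}W')$, where the intersection form vanishes. Thus $\int_M\tilde\alpha_a\w\tilde\alpha_b=0$. Outside $W'$ the integrand vanishes pointwise, because $Q(a,b)=0$. Hence $I(a,b)=0=Q(a,b)$.

The classes $[\tilde\alpha_b]$, $b\in V_1$, form a basis of $H^3(W')$, while $\tilde\alpha_a$ is exact on $W'$ for $a\in V_0$. By Poincar\'e duality, adding small closed forms supported in the interior of $W'$ changes the remaining components of $I$ by arbitrary small amounts, and leaves $I|_{V_0\times V_0}$ equal to zero. So we can make $I$ a multiple of $Q$.

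The pair is now admissible on $W'$. Proposition \ref{exact} replaces it there by a solution with the same infinite jet along $\partial W'$. We obtain a smooth solution on $M$, and Lemma \ref{reduce} gives a formal metric. The choice $X_0=D^5$ gives $(S^3\times S^3)\#(S^3\times S^3)$. \qed

\subsection{Proof of Corollary \ref{cor}}
For $k\geqslant2$, attach a $3$-handle to $S^2\times D^3$ along an embedded sphere of class $(k,0)$ in $S^2\times S^2$. The result $X_0$ is spin and has the homotopy type of $S^2\cup_ke^3$, so it is parallelisable. The corresponding $M$ is simply connected, with $H_2(M,\mathbb Z)=\mathbb Z/k$ and $\chi(M)=-2$. Compact symmetric spaces have non-negative Euler characteristic, which proves (i).

Rationally elliptic spaces also have non-negative Euler characteristic \cite{FHT}, so $M$ is rationally hyperbolic. A product of formal metrics is formal. The manifolds $M\times S^{n-6}$, $n\geqslant8$, therefore complete the proof of (ii). \qed

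\end{document}
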